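\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Threefold minimal log discrepancies are standardized}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mld(3)$ denote the set of minimal log discrepancies of log canonical threefold singularities. We prove that this set is standardized, as predicted by Liu, Meng, and Xie. Near any number $a$ that is neither zero nor a unit fraction, its elements other than $a$ have the form $a+I/n$ with $I$ fixed. Its accumulation points behave in the same way near every nonzero number, and its second-order accumulation points are exactly zero and the unit fractions.

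For threefold pairs with standard coefficients we prove the same statements and also a converse: near each such $a$, the denominators $n$ that occur form a finite union of arithmetic progressions.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Minimal log discrepancies}
Shokurov \cite{Sho88} introduced minimal log discrepancies in order to measure the singularities of the minimal model program. We work over $\CC$. If $(X,B)$ is a log canonical (lc) pair and $x\in X$ is a point of positive codimension, not necessarily closed, then $\mld_x(X,B)$ is the least log discrepancy of a prime divisor over $X$ whose center is the closure of $x$. Let $\mld(d)$ be the set of values obtained with $\dim X=d$ and $B=0$. Let $\mld(d,\cS)$ be the larger set obtained by allowing the coefficients of $B$ to lie in the standard set
$$\cS:=\{1-1/n: n\in\N\}\cup\{1\},\qquad \N=\{1,2,\ldots\}.$$

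Shokurov conjectured that sets of this kind satisfy the ascending chain condition (ACC). The general form of his conjecture, together with the lower semicontinuity recently proved by Landi \cite{Landi}, implies the termination of flips \cite{Sho04}. The ACC is known for surfaces \cite{Alexeev} and for toric pairs \cite{Borisov,Ambro06}. In dimension three it has been proved for canonical pairs with coefficients in a finite set \cite{Nakamura}, for terminal threefolds \cite{HLL}, and on a fixed threefold \cite{Kawakita}.

For varying non-canonical threefolds, previous work concerns the top of the range. The least log discrepancy of an exceptional divisor over such a threefold is bounded away from $1$ by a theorem of Jiang \cite{Jiang}. Liu and Xiao \cite{LX} found the sharp bound $12/13$, and Liu and Luo \cite{LL} showed that the largest accumulation point of these numbers is $5/6$.

\subsection{Standardized sets}
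The ACC says from which side an accumulation point is approached, but it does not say which numbers occur along the way. Liu, Meng, and Xie \cite{LMX} proposed an answer to this finer question. For $\Gamma\subseteq\R$, let $\partial\Gamma$ be the set of accumulation points of $\Gamma$, let $\partial^k\Gamma$ be the $k$-th iterate, and let $\partial^0\Gamma$ be the closure. They call $\Gamma$ \emph{standardized near $a$} if there are finitely many real numbers $b_j$ such that every element of $\Gamma$ sufficiently close to $a$ has the form $a+b_j/n$ with $n\in\N$. This is impossible when $a\in\partial^2\Gamma$. They call $\Gamma$ \emph{standardized} if each $\partial^k\Gamma$ is standardized near every point outside $\partial^{k+2}\Gamma$, and some $\partial^k\Gamma$ is empty.

The main theorem of \cite{LMX} is that the log canonical thresholds in any fixed dimension form a standardized set. That paper asks whether the same is true of minimal log discrepancies, and it proves this for surfaces, for canonical threefolds, and for singularities with an $\epsilon$-plt blow-up for a fixed $\epsilon$. The conjectural statement for $\mld(3)$ was used to guess the shape of the answer in \cite{LL}; see \cite[Example 1.8]{LMX}.

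\subsection{Main results}
We settle the question in dimension three. Say that $\Gamma$ is \emph{harmonic near $a$} if there are $\varepsilon>0$ and $I\in\N$ such that
$$\Gamma\cap(a-\varepsilon,a+\varepsilon)\subseteq\{a\}\cup\{a+I/n:n\in\N\}.$$
This property passes to subsets, closures, and finite unions. Put
$$\cU:=\{0\}\cup\{1/n:n\in\N\}.$$

\begin{theorem}\label{thm:main}
Let $\Gamma$ be either $\mld(3)$ or $\mld(3,\cS)$. Then $\Gamma$ is harmonic near every $a\notin\cU$, the set $\partial\Gamma$ is harmonic near every $a\neq0$, and $\partial^2\Gamma=\cU$. In particular, $\Gamma$ is standardized.
\end{theorem}

Theorem~\ref{thm:main} gives containments only. With standard coefficients we obtain an equality.

\begin{theorem}\label{thm:prog}
Let $a\in\R\setminus\cU$. There are $\varepsilon>0$, an integer $N\geq0$, and positive rationals $\alpha,\beta_1,\ldots,\beta_N$ such that
$$\{b\in\mld(3,\cS):0<|b-a|<\varepsilon\}=\bigcup_{j=1}^N\left\{a+\frac{1}{\alpha k+\beta_j}:k\in\Z_{\geq0}\right\}.$$
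\end{theorem}

Two comments are in order. First, no point of $\cU$ can be allowed in Theorem~\ref{thm:prog} or in the first assertion of Theorem~\ref{thm:main}, because $\cU=\partial^2\Gamma$. Second, we do not assume the ACC. For these two sets it follows from Proposition~\ref{prop:reduction} and Lemma~\ref{lem:limit}.

\subsection{Comparison with previous work}
Reduction to cyclic quotients of hypersurfaces in $\A^4$ is also the first step in \cite{Jiang,LX,LL}. We compute on these quotients with twisted arcs, following Denef and Loeser \cite{DL}, Ein, Musta\c{t}\u{a}, and Yasuda \cite{EMY}, and Nakamura and Shibata \cite{NS1,NS3}. Lemmas~\ref{lem:valuations} and~\ref{lem:adjunction} are variants of their results, and we include proofs because our groups may fix divisors. The normal forms in Lemma~\ref{lem:mild} are close to those of Ishii and Reguera \cite{IR}.

Limits of finite subgroups of a torus were applied to toric singularities by Borisov \cite{Borisov}, using work of Lawrence \cite{Lawrence}. Generic limits of power series are due to de Fernex and Musta\c{t}\u{a} \cite{dFM} and Koll\'ar \cite{Kollar08}. In Section~\ref{sec:prog} we use a device from the work of Jain and Kravitz \cite[Section 2.3]{JK} on Lonely Runner spectra. In a one-dimensional group, the gap between a rational point and a finite subgroup is a multiple of the mesh that depends only on congruence data, and this produces reciprocals of arithmetic progressions. In our setting the function being minimized changes with the subgroup, because the equation of the hypersurface does.

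\subsection{Future directions}
Our proofs use compactness and give no bounds for $I$ or $\alpha$. We do not know whether Theorem~\ref{thm:prog} holds for $\mld(3)$, since the pairs that we construct may have a boundary. The question of Liu, Meng, and Xie in dimensions four and higher is not addressed here.

\subsection{Organization of the paper}
Section~\ref{sec:reduction} translates the problem into one about power series in four variables. Theorems~\ref{thm:main} and~\ref{thm:prog} are proved in Sections~\ref{sec:main} and~\ref{sec:prog}, respectively.

\section{Reduction to power series}\label{sec:reduction}

\subsection{Proof strategy}
Up to an integer shift, a klt threefold minimal log discrepancy is the minimum of a function $\Phi_f$ over the positive points of a lattice $\Lambda\supseteq\Z^4$. Here $f$ is a power series, and $\Phi_f$ is a linear term plus the codimension of a set of arcs. We show that the minimum is attained in a bounded region.

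A sequence $(\Lambda_i,f_i)$ then has a limit $(L,g)$, where $L$ is a closed subgroup of $\R^4$ and $\Phi_g$ is linear along the components of $L$. If the minima tend to $a\notin\cU$ without being equal to $a$, then $L$ turns out to be a union of lines, and $\Phi_g$ takes the value $a$ where one of these lines enters the positive orthant. The points of $\Lambda_i$ on this line have spacing $1/r_i$ for some $r_i\in\N$, and one of the first few of them computes the minimum. This gives the form $a+I/n$. For Theorem~\ref{thm:prog}, we move $r_i$ along an arithmetic progression and modify $f_i$ so that the corresponding point still computes the minimum.

\subsection{Contact loci}
Let $e_1,\ldots,e_4$ be the standard basis of $\R^4$. Write $e_J=\sum_{j\in J}e_j$ and $\one=(1,1,1,1)$. For $w\in\R^4$, put $|w|=w_1+\cdots+w_4$ and $J(w)=\{j:w_j=0\}$. Inequalities between vectors are coordinatewise.

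Throughout, $L$ is a closed subgroup of $\R^4$ containing $\Z^4$, and we call it a \emph{lattice} if it is discrete. Its identity component $L^\circ$ is a rational subspace, and its other components are rational translates of $L^\circ$. It is determined by
$$L^\vee:=\{m\in\Z^4:\ip{m}{w}\in\Z\text{ for all }w\in L\}.$$
The \emph{exponents} of $f=\sum_m\gamma_mx^m\in\CC[[x_1,\ldots,x_4]]$ are the vectors $m$ with $\gamma_m\neq0$. We call $f$ \emph{$L$-homogeneous} if $f\neq0$, $f(0)=0$, and all exponents lie in one coset $\psi+L^\vee$. In this case define a linear form on $L^\circ$ by
$$\chi(u):=|u|-\ip{\psi}{u}.$$

A \emph{weight pair} for $(L,f)$ is a pair $(w,s)$ such that $w\in L$, $w\geq0$, the coset $w+L^\circ$ contains a positive vector, and $s\in\ip{\psi}{w}+\Z$. If $u\in L^\circ$ and $w+u\geq0$, then we can \emph{slide} to the weight pair
$$(w,s)+u:=(w+u,\;s+\ip{\psi}{u}).$$
Sliding does not change the integers $\ip{m}{w}-s$ attached to the exponents $m$. Call an exponent \emph{active} if this integer is negative. Since we can slide to a positive $w$, only finitely many exponents are active.

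Let $R=\CC[[t]]$, and write $t^wy=(t^{w_1}y_1,\ldots,t^{w_4}y_4)$. The \emph{contact locus}
$$C_f(w,s):=\Bigl\{y\in R^4:\sum_{m\text{ active}}\gamma_m\,t^{\ip{m}{w}-s}y^m\in R\Bigr\}$$
expresses the condition $\ord_tf(t^wy)\geq s$. It is a closed cylinder, that is, it is cut out by polynomials in finitely many coefficients of $y$. Let $c_f(w,s)$ be its codimension, and call the irreducible components of that codimension \emph{top components}. Define
$$\Phi_f(w,s):=|w|-s+c_f(w,s),\qquad \mu(L,f):=\inf_{(w,s)}\Phi_f(w,s).$$
A weight pair attaining the infimum is \emph{optimal}.

\begin{lemma}\label{lem:basic}
Let $(w,s)$ be a weight pair for $(L,f)$.
\begin{enumerate}[\rm(a)]
\item Sliding by $u$ preserves the contact locus and adds $\chi(u)$ to $\Phi_f$.
\item For $n\in\Z_{\geq0}^4$, we have $\Phi_f(w+n,s)=|w|-s+\codim\bigl(C_f(w,s)\cap t^nR^4\bigr)\geq\Phi_f(w,s)$.
\item We have $\Phi_f(w,s+1)\leq\Phi_f(w,s)$.
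\item With $\psi$ fixed, $c_f(w,s)$ is a lower semicontinuous function of finitely many coefficients of $f$, and its level sets are constructible over $\Q$.
\item Suppose that $u\in\Z^4$ satisfies $\ip{m-\psi}{u}\geq0$ for all active $m$. Then deleting the terms with $\ip{m-\psi}{u}>0$ does not increase $c_f(w,s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from the definitions. For the rest we may assume that $w>0$. Give the coefficient of $t^k$ in $y_j$ the positive degree $w_j+k$. The equations of the contact locus are then homogeneous with no constant term, so every component contains $y=0$. Thus the codimension can be computed at that point. Increasing $s$ by $1$ adds one equation, which gives (c), and semicontinuity of fiber dimension gives (d). For (e), the substitution $y\mapsto\lambda^uy$ shows that the codimension is unchanged if each $\gamma_m$ is multiplied by $\lambda^{\ip{m-\psi}{u}}$, where $\lambda\in\CC^\times$. Now let $\lambda\to0$ and apply (d).
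\end{proof}

\subsection{Valuations and quotients}
A \emph{divisorial valuation} on a variety $Y$ is $v=q\ord_E$, where $q\in\Q_{>0}$ and $E$ is a prime divisor over $Y$. We write $A_Y(v)$ for $q$ times the log discrepancy of $E$. If a finite abelian group $G$ acts on $Y$, we call $v$ \emph{$G$-integral} if it is integer-valued on $\CC(Y)^G$. This is equivalent to being $G_v$-integral, where $G_v$ is the inertia group of $v$. The group $G_v$ preserves $v$ and fixes its center pointwise. We use three standard facts.

\begin{enumerate}[(V1)]
\item Let $Y$ be klt, and define $\Delta$ on $Y/G$ so that $K_{Y/G}+\Delta$ pulls back to $K_Y$. Then $(Y/G,\Delta)$ is klt with standard coefficients. Its minimal log discrepancy at a point is the least $A_Y(v)$ over the $G$-integral divisorial valuations centered above that point \cite[proof of Proposition 5.20]{KM}.
\item If $(X,B)$ is lc and $\eta$ is the generic point of a subvariety $Z$, then $\mld_p(X,B)=\mld_\eta(X,B)+\dim Z$ for a general closed point $p\in Z$ \cite[Proposition 2.1]{Ambro99}.
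\item Let $Z$ be smooth, and let $C$ be an irreducible closed cylinder of arcs that does not dominate $Z$. The order of vanishing along a general arc of $C$ is an integer-valued divisorial valuation $v$ with $A_Z(v)\leq\codim C$. Every integer-valued divisorial valuation with a center on $Z$ arises, with equality, from a cylinder that is invariant under reparametrization \cite{ELM,dFEI}.
\end{enumerate}

For a lattice $\Lambda$, the group $G=\Lambda/\Z^4$ acts diagonally on $\A^4$. The $\Lambda$-homogeneous series are the nonzero semi-invariants that vanish at the origin. We abbreviate $A_{\A^4}$ to $A$.

\begin{lemma}\label{lem:valuations}
Let $w\in\Lambda$ be positive, and let $C\subseteq R^4$ be an irreducible closed cylinder. Then $v(h):=\min_{y\in C}\ord_th(t^wy)$ defines a $G$-integral divisorial valuation centered at $0$, and $A(v)\leq|w|+\codim C$. Every $G$-integral divisorial valuation centered at $0$ arises in this way with equality. Consequently $\mu(\Lambda,f)$ is the infimum of $A(v)-v(f)$ over these valuations.
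\end{lemma}

\begin{proof}
Let $Z=\A^5$ have coordinates $(y,t)$. The arcs on $Z$ along which $t$ has order $1$ are the reparametrizations of the arcs $(y(t),t)$. By (V3), the cylinder $C$ therefore gives an integer-valued divisorial valuation $\tilde v$ on $Z$ with $\tilde v(t)=1$ and $A_Z(\tilde v)\leq\codim C+1$. Moreover, all such valuations arise with equality.

Choose $r\in\N$ with $rw\in\Z^4$, and put $\tau=t^{1/r}$ and $x=t^wy$. Extend $\tilde v$ to $\CC(y,\tau)=\CC(x,\tau)$. Its restriction to $\CC(x)$ is $v$, which is therefore divisorial. It is $G$-integral because invariant polynomials in $x$ lie in $\CC[y,t]$. Since $r\,dx\wedge d\tau/\tau=t^{|w|}dy\wedge dt/t$, we have
$$|w|+A_Z(\tilde v)-1=A_{\A^4\times\A^1}(\tilde v)-\tilde v(\tau)\geq A(v).$$
To see the inequality, let $Y$ be a smooth model on which the center of $v$ is a smooth divisor $E$, and use that $(Y\times\A^1,E\times\A^1+Y\times\{0\})$ is lc. Equality holds when $\tilde v$ is given by
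\begin{equation}\label{eq:gauss}
\tilde v\Bigl(\sum_kh_k(x)\tau^k\Bigr)=\min_k\,\bigl(v(h_k)+k/r\bigr).
\end{equation}

Conversely, let $v$ be $G$-integral and centered at $0$. Then $w:=(v(x_j))_j$ lies in $\Lambda$. Define $\tilde v$ by \eqref{eq:gauss}. It is nonnegative on $\CC[y,t]$, and it suffices to check that it is integer-valued there. For a polynomial $h(x)$, the number $v(h)$ is the least value of $v$ on the $G_v$-eigencomponents of $h$. Since $v$ is $G_v$-integral, it follows that $v(h)\equiv\ip{m}{w}\pmod 1$ for some exponent $m$ of $h$. Finally, if $\sum_kh_k\tau^k\in\CC[y,t]$, then every exponent $m$ of $h_k$ satisfies $\ip{m}{w}+k/r\in\Z$.
\end{proof}

In particular, $\mu(\Lambda,f)$ is invariant under equivariant formal changes of coordinates.

\begin{lemma}\label{lem:adjunction}
Let $G=\Lambda/\Z^4$ act on a smooth fourfold $W$ and fix a point $p$, with the action given diagonally in local coordinates $x_1,\ldots,x_4$ at $p$. Let $X\ni p$ be a klt hypersurface with semi-invariant equation $f$. Then $\mu(\Lambda,f)$ is the minimal log discrepancy of $(X/G,\Delta)$ at the image of $p$.
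\end{lemma}

\begin{proof}
The pair $(W,X)$ is plt near $p$ by \cite[Theorem 5.50]{KM}. Take an equivariant log resolution $W'\to W$ of $X$ and the maximal ideal of $p$, such that distinct exceptional divisors in the same orbit are disjoint. Let $X'$ be the strict transform of $X$. At a point $q$ above $p$, there are local coordinates $\xi_1,\ldots,\xi_4$ that are semi-invariant under the stabilizer of $q$ and include equations of those exceptional divisors, and of $X'$, that pass through $q$. Let $\Lambda_q$ be the lattice describing the action of this stabilizer. Let $b_j$ be the log discrepancy of $(W,X)$ along $\{\xi_j=0\}$. It is $0$ for $X'$ and at least $1$ otherwise.

If $v$ is $G$-integral and its center contains $q$, then $(v(\xi_j))_j\in\Lambda_q$ and
$$A_W(v)-v(f)\geq\sum_jb_jv(\xi_j).$$
Conversely, a monomial valuation with nonnegative weights in $\Lambda_q$ is $G$-integral and gives equality. When $X'=\{\xi_4=0\}$, adjunction gives the same two statements for valuations on $X$, with $A_X(v)$ on the left and with the projection of $\Lambda_q$ to the first three coordinates.

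Given a $G$-integral valuation on $X$ centered at $p$, lift its three weights to a nonnegative vector of $\Lambda_q$. By Lemma~\ref{lem:valuations}, the resulting monomial valuation shows that $\mu(\Lambda,f)$ is at most the minimal log discrepancy. For the reverse inequality, note that $\mu(\Lambda,f)$ is attained, because the values of $\Phi_f$ are nonnegative with bounded denominators. Lemmas~\ref{lem:basic}(c) and~\ref{lem:valuations} then give $G$-integral valuations centered at $p$ with $A_W(v)-v(f)=\mu(\Lambda,f)$ and with $v(f)$ arbitrarily large. Their values on the exceptional divisors are at most $\mu(\Lambda,f)$, so one of them has its center in $X'$. Its first three weights define a $G$-integral monomial valuation on $X$, centered at $p$, with log discrepancy at most $\mu(\Lambda,f)$.
\end{proof}

\subsection{Mild power series}
We need a class of series that contains the equations of terminal hypersurfaces and is closed under limits. Call a nonzero series $f$ with $f(0)=0$ \emph{mild} if $\mu(\Z^4,f)\geq2$. Let $\mathfrak b_f$ be the ideal generated by the first partial derivatives of $f$ and the $2\times2$ minors of its Hessian matrix. This ideal does not depend on the coordinates.

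\begin{lemma}\label{lem:mild}
There is an absolute constant $\delta>0$ with the following property. If $\Phi_f(\one,6)\geq2$, then $f$ is mild of multiplicity at most $2$, and
$$A(v)\geq v(f)+\delta\,v(\mathfrak b_f)$$
for every divisorial valuation $v$ centered at $0$. In particular, mildness is an open condition, defined over $\Q$, on the terms of degrees $1$ through $5$.
\end{lemma}

\begin{proof}
The hypothesis is independent of the coordinates. By Lemma~\ref{lem:basic}(b) and (c), it implies that in every coordinate system $f$ has an active exponent for each of the pairs
$$((1,1,1,1),3),\qquad((2,1,1,1),4),\qquad((3,2,1,1),6).$$
The first pair shows that the multiplicity is at most $2$. So we may assume that $f$ is $x_1$, or $x_1x_2+h(x_3,x_4)$, or $x_1^2+h(x_2,x_3,x_4)$ with $h$ of multiplicity at least $3$. In the last case, the second pair shows that the cubic part of $h$ is nonzero. If it is not a cube, then the plane cubic that it defines has a smooth point, and we can arrange that it contains $x_2^2x_3$ but not $x_2^3$. If it is $x_2^3$, then the third pair shows that $h$ contains $x_3^4$, $x_2x_3^3$, or $x_3^5$ after a general linear change of $x_3,x_4$. Thus, for suitable positive weights, the initial form $f_0$ of $f$ is, up to scaling the variables, one of
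$$x_1,\quad x_1x_2,\quad x_1^2+x_2^2x_3,\quad x_1^2+x_2^3+x_3^4,\quad x_1^2+x_2^3+x_2x_3^3,\quad x_1^2+x_2^3+x_3^5.$$

Each pair $(\A^4,\{f_0=0\})$ is lc, with minimal log discrepancy at least $2$ at the origin. Its lc centers are the components of $\{f_0=0\}$ and, in the second and third cases, the plane $\{x_1=x_2=0\}$. None of them lies in the zero locus of $\mathfrak b_{f_0}$. Hence $f_0$ is mild and satisfies the displayed inequality for some $\delta>0$.

By (V3), these two properties amount to lower bounds for the codimensions of the sets of arcs through $0$ along which the series and its ideal $\mathfrak b$ vanish to at least prescribed orders. These codimensions are lower semicontinuous, as in Lemma~\ref{lem:basic}(d). Since $f$ degenerates to $f_0$ by rescaling, both properties hold for $f$.
\end{proof}

A \emph{mild pair} $(\Lambda,f)$ consists of a lattice and a mild $\Lambda$-homogeneous series. The point of the next lemma is that the bound does not depend on the lattice.

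\begin{lemma}\label{lem:bounded}
There is an absolute constant $\ell$ such that every mild pair $(\Lambda,f)$ has an optimal weight pair with $w\in(0,1]^4$ and $0<s\leq\ell$. Also $0\leq\mu(\Lambda,f)\leq3$.
\end{lemma}

\begin{proof}
The values of $\Phi_f$ are nonnegative with bounded denominators, and $\Phi_f(\one,1)=3$. By Lemma~\ref{lem:basic}(b), the minimum is attained with $w\in(0,1]^4$. For this $w$, take the least optimal $s$. Let $\sigma\in(0,2]$ be the least value of $\ip{m}{w}$ on the exponents of $f$, and put $F(y)=t^{-\sigma}f(t^wy)\in\CC[y][[t]]$. Clearly $s\geq\sigma$. Set $k=3/\delta+4$, and suppose for contradiction that $s=\sigma+n+1$ with $n>3k+3$.

The minimality of $s$ gives $c_f(w,s)=c_f(w,s-1)$. So a top component $C$ of $\{\ord F\geq n+1\}$ is also a component of $\{\ord F\geq n\}$. Let $y$ be a general point of $C$, so that it lies on no other component of the latter set. The valuation $v$ attached to $(w,C)$ satisfies $\delta v(\mathfrak b_f)\leq A(v)-v(f)\leq3$. Hence some first derivative or $2\times2$ Hessian minor of $F$ has order at most $k$ at $y$. Write
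$$F(y+\beta)=F(y)+l(\beta)+q(\beta)+O(\beta^3),$$
with $l$ linear and $q$ quadratic over $R$. We claim that there is $\beta\in R^4$ with $\ord\beta>n/3$ and $\min\{\ord l(\beta),\ord q(\beta)\}=n$.

If the $j$-th partial derivative has order $k'\leq k$, take $\beta=t^{n-k'}e_j$. Otherwise diagonalize $q$ over $R$ as $t^{k_1}z_1^2+t^{k_2}z_2^2+\cdots$, with $k_1+k_2\leq k$. If $n\equiv k_j\pmod2$ for some $j\in\{1,2\}$, take $z_j=t^{(n-k_j)/2}$. If not, take
$$z_1=(1+t)\,t^{(n-1-k_1)/2},\qquad z_2=\sqrt{-1}\;t^{(n-1-k_2)/2}.$$
Set the remaining coordinates equal to zero. In both cases $\ord q(\beta)=n$ and $\ord\beta\geq(n-1-k)/2>n/3$. If $\ord l(\beta)<n$, multiply $\beta$ by the power of $t$ that raises this order to $n$. This proves the claim.

The line $y+\CC\beta$ now lies in $\{\ord F\geq n\}$ and passes through $y$, but it is not contained in $C$. This contradicts the choice of $y$. So $\ell=3k+6$ works.
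\end{proof}

\subsection{Passing between threefolds and mild pairs}
Let $\cH\subseteq[0,3]$ be the set of values $\mu(\Lambda,f)$ over all mild pairs. Let $\cH_0\subseteq\cH$ be the set of values for which $f$ can be taken to have at worst an isolated singularity. Finally, put
$$\cH_1:=\cU\cup\{a\geq0:a+1\in\cH\}.$$

If $f$ has multiplicity $1$, then we may use it as a coordinate, say $f=x_4$. Then $\mu(\Lambda,f)$ is the least coordinate sum of a positive vector in the projection $\Lambda'\subseteq\R^3$ of $\Lambda$, so we may replace $\Lambda$ by $\Lambda'\times\Z$. Accordingly, call a mild pair \emph{normalized} if either $f$ has multiplicity $2$, or $f=x_j$ and $e_j\in\Lambda^\vee$ for some $j$. In the definitions of $\cH$ and $\cH_0$ it suffices to use normalized pairs.

\begin{lemma}\label{lem:top}
If $a\geq0$ and $a+z\in\cH$ for an integer $z\geq2$, then $a\in\cU$.
\end{lemma}

\begin{proof}
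We may assume that $a>0$, so $z=2$. Write $a+2=\mu(\Lambda,f)$. Since $\Phi_f(\one,2)>2$, the multiplicity of $f$ is $1$. Let $\Lambda'$ be as above. If $w\in\Lambda'$ has $k$ non-integer coordinates, then the representatives of $w$ and $-w$ in $(0,1]^3$ have total coordinate sum $6-k$. This must exceed $4$, so $k\leq1$. Up to the order of the coordinates, it follows that $\Lambda'=\frac1n\Z\times\Z^2$ and $a=1/n$.
\end{proof}

\begin{proposition}\label{prop:reduction}
The set $\mld(3,\cS)$ is contained in the closure of $\cH_0\cup\cH_1$.
\end{proposition}

\begin{proof}
Let $a=\mld_x(X,B)$. Pass to a $\Q$-factorial dlt modification, and replace $x$ by the center of a divisor that computes $a$. Changing each coefficient $1$ to $1-1/n$ gives klt pairs whose minimal log discrepancies at $x$ tend to $a$. So we may assume that $(X,B)$ is klt.

After shrinking $X$, take the index one cover $\pi:\tilde X\to X$ of $K_X+B$, with cyclic Galois group $G$. Since the coefficients are standard, $K_{\tilde X}=\pi^*(K_X+B)$ is Cartier \cite[Section 2.3]{Kollar13}, and so $\tilde X$ is canonical. Running the $G$-equivariant minimal model program over $\tilde X$ on an equivariant resolution gives a crepant model $Y\to\tilde X$ with terminal singularities and $K_Y$ Cartier. By Reid's theorem \cite[Corollary 5.38]{KM}, the threefold $Y$ has only isolated hypersurface singularities. Their equations are mild by Lemma~\ref{lem:adjunction} applied with the trivial group.

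Let $v$ be a $G$-integral valuation computing $a$, and let $Z\subseteq Y$ be its center. Every $G_v$-integral valuation is $G$-integral, so $a$ is the minimal log discrepancy of the quotient pair $(Y/G_v,\Delta)$ at the generic point of the image of $Z$. Near a general closed point of $Z$, embed $Y$ equivariantly for $G_v$ in a smooth fourfold. Then (V2) and Lemma~\ref{lem:adjunction} give $a+\dim Z\in\cH_0$. By Lemma~\ref{lem:top}, we conclude that $a\in\cH_0\cup\cH_1$.
\end{proof}

The following partial converse is needed only for Theorem~\ref{thm:prog}.

\begin{lemma}\label{lem:realize}
Let $(\Lambda,f)$ be a mild pair, and let $\mathfrak a$ be the ideal generated by all monomials with exponent in $\psi+\Lambda^\vee$. Suppose that $\mathfrak a$ is contained in none of the ideals $(x_j)$ and $(x_j,x_l)^2$. Then $\mu(\Lambda,f)\in\mld(3,\cS)$.
\end{lemma}

\begin{proof}
Let $D$ be a large multiple of $[\Lambda:\Z^4]$. By Lemmas~\ref{lem:mild} and~\ref{lem:bounded}, terms of degree at least $D$ affect neither mildness nor $\mu$. Truncate $f$ in degree $D$, and add a general linear combination of the monomials $x_j^Dx^m$, where $x^m$ runs over the minimal monomial generators of $\mathfrak a$. By Bertini's theorem, the resulting hypersurface $X$ is smooth outside the origin and the zero locus of $\mathfrak a$. By hypothesis, this locus is a union of coordinate subspaces of dimension at most $2$, and $X$ has multiplicity at most $1$ along each coordinate plane. So the singular locus of $X$ has dimension at most $1$.

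Since mildness is open, $(\A^4,X)$ has minimal log discrepancy at least $2$ at all closed points near $0$. By (V2), its lc centers through $0$ have dimension at least $2$. An lc center of dimension $2$ would lie in the singular locus of $X$. Hence the pair is plt near $0$, so $X$ is klt there, and Lemma~\ref{lem:adjunction} applies.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\subsection{Limits of mild pairs}
We say that a sequence of mild pairs $(\Lambda_i,f_i)$ \emph{converges} to $(L,g)$ if the following hold.
\begin{enumerate}[(i)]
\item We have $\Lambda_i\subseteq L$ for all $i$, and each $m\in\Z^4\setminus L^\vee$ lies in only finitely many $\Lambda_i^\vee$.
\item Let $P$ be a polynomial over $\Q$ in finitely many Taylor coefficients. Then, for all large $i$, we have $P(f_i)=0$ if and only if $P(g)=0$.
\end{enumerate}

Every sequence has a convergent subsequence. Indeed, by a diagonal argument we may assume that each of the countably many statements $m\in\Lambda_i^\vee$ and $P(f_i)=0$ is eventually true or eventually false. The vectors $m$ for which the first is eventually true form a finitely generated group, which we take as $L^\vee$. The polynomials $P$ for which the second is eventually true form a prime ideal. Its residue field is countable, so it embeds in $\CC$, and this gives the coefficients of $g$.

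Fix a convergent sequence. By (i) and Weyl's criterion, $\Lambda_i/\Z^4$ equidistributes in $L/\Z^4$, so every point of $L$ is a limit of points of $\Lambda_i$. The series $g$ is $L$-homogeneous, and it is mild by Lemma~\ref{lem:mild}. Take $\psi$ to be an exponent of $g$, so that it is also an exponent of $f_i$ for large $i$.

Let $g_i$ be the sum of the terms of $f_i$ with exponents in $\psi+L^\vee$. By (i), the multiplicity of $f_i-g_i$ tends to infinity. So (ii) and Lemma~\ref{lem:basic}(d) show that each weight pair $(w,s)$ for $(L,g)$ satisfies
\begin{equation}\label{eq:generic}
c_{g_i}(w,s)=c_g(w,s)\quad\text{for large }i.
\end{equation}

Since $w+L^\circ$ contains a positive vector, there is $u\in L^\circ\cap\Z^4$ with $u_j>0$ for all $j\in J(w)$. Fix any such $u$. Suppose that $d_i\in L^\circ$ tends to $0$ and that $w+d_i$ is a positive vector of $\Lambda_i$. Then, for large $i$,
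\begin{equation}\label{eq:positive}
\ip{m-\psi}{u}>0\quad\text{for every exponent $m$ of $f_i-g_i$ that is active at }(w,s)+d_i.
\end{equation}
This is because the coordinates $m_j$ with $j\notin J(w)$ are bounded, while $|m|$ tends to infinity.

From now on, put $a_i:=\mu(\Lambda_i,f_i)$ and $a:=\mu(L,g)$.

\begin{lemma}\label{lem:limit}
After passing to a subsequence, there are an optimal pair $(w,s)$ for $(L,g)$ and vectors $d_i\to0$ in $L^\circ$ such that $(w,s)+d_i$ is optimal for $(\Lambda_i,f_i)$, and
$$c_{f_i}((w,s)+d_i)=c_g(w,s),\qquad a_i=a+\chi(d_i)\geq a.$$
\end{lemma}

\begin{proof}
First let $(w,s)$ be any weight pair for $(L,g)$ with $w>0$. Choose $d_i\to0$ with $w+d_i\in\Lambda_i$, and note that $d_i\in L^\circ$ for large $i$. The exponents of $f_i$ that are active at $(w,s)+d_i$ have bounded degree, so they belong to $g_i$ for large $i$. By \eqref{eq:generic}, we get $a_i\leq\Phi_g(w,s)+\chi(d_i)$. Every weight pair can be made positive by an arbitrarily small slide, so $\limsup a_i\leq a$.

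Now choose optimal pairs for $(\Lambda_i,f_i)$ as in Lemma~\ref{lem:bounded}. On a subsequence they converge, and then they have the form $(w,s)+d_i$, where $(w,s)$ is a weight pair for $(L,g)$ and $d_i\to0$ in $L^\circ$. By \eqref{eq:positive}, Lemma~\ref{lem:basic}(e), and \eqref{eq:generic}, the integer $n_i:=c_{f_i}((w,s)+d_i)-c_g(w,s)$ is nonnegative for large $i$. We have
$$a_i=\Phi_g(w,s)+\chi(d_i)+n_i.$$
Comparison with the first paragraph shows that $(w,s)$ is optimal and that $n_i=0$ for large $i$. Finally, $a_i=\Phi_g((w,s)+d_i)\geq a$.
\end{proof}

In the rest of this section, ``optimal'' refers to $(L,g)$.

\subsection{One-dimensional limits}\label{sec:line}
Suppose in this subsection that $\dim L^\circ=1$ and $\chi\neq0$. Let $u$ be the primitive integer vector in $L^\circ$ with $\chi(u)>0$, and define $r_i\in\N$ by $\Lambda_i\cap L^\circ=\Z u/r_i$.

An optimal pair $(w,s)$ cannot slide in the direction $-u$, so some $j$ has $w_j=0<u_j$. In particular, $w$ is rational. Since the line $w+\R u$ contains a positive vector, in fact $u_j>0$ for every $j\in J(w)$.

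\begin{lemma}\label{lem:line}
In Lemma~\ref{lem:limit} we can arrange that $d_i=(\rho/r_i)u$ for a fixed rational $\rho>0$. Thus
$$a_i=a+\frac{\rho\,\chi(u)}{r_i}.$$
\end{lemma}

\begin{proof}
Write $d_i=(\rho_i/r_i)u$. Then $\rho_i>0$, because $w+d_i>0$. If $q\in\N$ satisfies $qw\in\Z^4$, then $qd_i\in\Lambda_i$, so $q\rho_i\in\Z$. It therefore suffices to prove that $\rho_i\leq s+1$ for large $i$. Here $s\geq0$ by the construction in Lemma~\ref{lem:limit}.

Suppose that $\rho_i>s+1$. Then $w+d_i-u/r_i$ is also a positive vector of $\Lambda_i$. Each exponent $m$ of $f_i$ satisfies $\ip{m-\psi}{u}=nr_i$ for some $n\in\Z$. At the pair $(w,s)+(\rho/r_i)u$, the power of $t$ attached to $m$ is
\begin{equation}\label{eq:power}
\ip{m}{w}-s+n\rho.
\end{equation}
We compare $\rho=\rho_i$ with $\rho=\rho_i-1$. If $n=0$, the power does not change. If $n>0$, it is positive in both cases. If $n<0$, it is nonnegative at $\rho_i$ by \eqref{eq:positive}, and it is larger at $\rho_i-1$. So the two contact loci coincide. The second pair therefore has $\Phi_{f_i}=a_i-\chi(u)/r_i<a_i$, which is impossible.
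\end{proof}

\subsection{The dimension of the limit}
We next show that the hypothesis $\dim L^\circ=1$ is automatic when $\chi\neq0$ and $a\notin\cU$. The idea is that the vanishing coordinates of an optimal weight allow us to move away from the origin.

Let $(w,s)$ be optimal, with $w$ rational and $s>0$. Let $C$ be a top component of $C_g(w,s)$, and put $J=J(w)$. Let $\A^J\subseteq\A^4$ be the coordinate subspace spanned by the $e_j$ with $j\in J$. We call the closure $Z\subseteq\A^J$ of $\{y_J(0):y\in C\}$ an \emph{optimal center}. The algebraic torus with one-parameter subgroups $L^\circ\cap\Z^4$ preserves the contact locus. Being connected, it preserves $C$ and $Z$.

\begin{lemma}\label{lem:center}
If $Z$ is an optimal center, then $a+\dim Z\in\cH$.
\end{lemma}

\begin{proof}
Choose $u\in L^\circ\cap\Z^4$ that is positive on $J$. This one-parameter subgroup contracts $\A^J$ to the origin, so $0\in Z$. Also $\ip{m}{u}$ is constant on the exponents of $g$, so $g$ is a power series in the variables outside $J$ whose coefficients are polynomials in the variables in $J$. Hence $g_p(x):=g(p+x)$ is defined for $p\in\A^J$. Since $s>0$, we have $g_p(0)=0$ for all $p\in Z$. By Lemma~\ref{lem:mild}, the series $g_p$ is mild for general $p\in Z$.

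Put $\Lambda=\Z^4+\Z w\subseteq L$. We have $e_j\in\Lambda^\vee$ for $j\in J$, so $g_p$ is $\Lambda$-homogeneous. By Lemma~\ref{lem:basic}(b), we can compute $\mu(\Lambda,g_p)$ using only the pairs $(w'+e_J,s')$ with $w'\geq0$ and $J(w')=J$. Each such $(w',s')$ is a weight pair for $(L,g)$. Substituting $y_j=p_j+ty_j'$ for $j\in J$ gives
$$\Phi_{g_p}(w'+e_J,s')=|w'|-s'+\codim\{y\in C_g(w',s'):y_J(0)=p\}.$$
There are countably many pairs $(w',s')$. For very general $p\in Z$, the right-hand side is therefore always at least $\Phi_g(w',s')+\dim Z\geq a+\dim Z$. For $(w',s')=(w,s)$, the fiber of $C$ over $p$ shows that it is at most $a+\dim Z$. Thus $\mu(\Lambda,g_p)=a+\dim Z$.
\end{proof}

\begin{proposition}\label{prop:dimension}
Suppose that the pairs $(\Lambda_i,f_i)$ are normalized, that $\chi\neq0$, and that $a\notin\cU$. Then $\dim L^\circ=1$ and $a+1\in\cH$.
\end{proposition}

\begin{proof}
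Put $d=\dim L^\circ\geq1$. By Lemmas~\ref{lem:center} and~\ref{lem:top}, every optimal center has dimension at most $1$. It suffices to find one of dimension at least $d$.

Take an optimal pair $(w,s)$ and a top component $C$. Let $n_j$ be the order of $y_j$ at a general point of $C$. By Lemma~\ref{lem:basic}(b), we may replace $w$ by $w+n$ and $C$ by $t^{-n}C$. Then a general $y\in C$ has $y_j(0)\neq0$ for every $j$. On the polyhedron $(w+L^\circ)\cap\R_{\geq0}^4$, the function $w'\mapsto\chi(w'-w)$ has minimum $0$, and this minimum is attained at a vertex. Slide to such a vertex. Now $w$ is rational, and $L^\circ$ projects injectively to $\R^J$, where $J=J(w)$. If $s>0$, then the optimal center of $C$ contains a torus orbit of dimension $d$, and we are done.

Suppose that $s\leq0$. No exponent is active at $(w,s)$, and optimality forces some exponent to be active at $(w,s+1)$. Hence $s=0$, $a=|w|$, and the restriction $g_J$ of $g$ to $\A^J$ is nonzero. The pair $(w,1)$ is also optimal, and its contact locus is $\{g_J(y_J(0))=0\}$. This gives an optimal center of dimension $|J|-1$. So $|J|\leq2$, and we are done unless $|J|=d$. We show that this last case cannot occur.

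If $|J|=d$, then $L^\circ\to\R^J$ is an isomorphism, so $g_J$ has only one term. For $j\in J$, let $u^j\in L^\circ$ be the vector that projects to $e_j$. If $x_j$ divides $g_J$, then $(w+e_j,1)$ has no active exponents and is optimal. It can slide in both directions along $u^j$, so $\chi(u^j)=0$. Since $\chi\neq0$, we can number the variables so that $J=\{1,2\}$ and $g_J$ is a scalar multiple of $x_1^k$. We have $k\geq2$, since otherwise normalization would give $e_1\in L^\vee$, which contradicts the existence of $u^1$.

Write $u^1=(1,0,p,q)$ with $p\geq q$. The equation $\chi(u^1)=0$ says that $p+q=k-1$, so $p>0$. The pairs
$$(w+e_1+\tau u^1,\;1+k\tau)$$
are optimal and have no active exponents, as long as the weight is nonnegative. If one of them has $1+k\tau>0$ and two vanishing coordinates, then it gives an optimal center of dimension at least $2$, which is impossible. The choice $\tau=-w_4/q$ therefore rules out $q<0$. If $q>0$, then $u^2+Nu^1$ is positive for large $N$. In that case $(0,0)$ is a weight pair and $a=0$, contrary to assumption. So $q=0$ and $p=k-1$. The choice $\tau=-w_3/(k-1)$ now rules out $w_3<1/2$.

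For large $N$, the first three coordinates of $u^2+Nu^1$ are positive. It follows that $(e_4,0)$ and $(2w-e_3,0)$ are weight pairs. They give $a\leq1$ and $a\leq2a-1$. Thus $a=1\in\cU$, a contradiction.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $a\notin\cU$, and let $a_i\to a$ be a sequence in $\cH\setminus\{a\}$. Represent it by normalized mild pairs and pass to a convergent subsequence. Lemma~\ref{lem:limit} shows that the limit satisfies $\mu(L,g)=a$ and $\chi\neq0$. By Proposition~\ref{prop:dimension} and Lemma~\ref{lem:line}, we have $a+1\in\cH$, and there is $I\in\N$ such that $a_i-a\in\{I/n:n\in\N\}$ for infinitely many $i$. If $\cH$ were not harmonic near $a$, we could have chosen the sequence with $a_i-a\notin\{i!/n:n\in\N\}$ for every $i$, which is a contradiction. So $\cH$ is harmonic near every $a\notin\cU$, and $\partial\cH\subseteq\cH_1$.

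Apply this to $a+1$, where $a>0$. We find that $\cH_1$ is harmonic near every nonzero number. We also find that a positive $a\in\partial\cH_1$ satisfies $a+2\in\cH$, so $\partial\cH_1\subseteq\cU$ by Lemma~\ref{lem:top}. Proposition~\ref{prop:reduction} now gives
\begin{equation}\label{eq:containments}
\Gamma\subseteq\cH_0\cup\cH_1,\qquad\partial\Gamma\subseteq\cH_1,\qquad\partial^2\Gamma\subseteq\partial\cH_1\subseteq\cU.
\end{equation}

It remains to show that $\cU\subseteq\partial^2\mld(3)$. Let $m,n\geq2$, let $k$ be a positive multiple of $n$, and put $r=mk+1$. Consider the cyclic quotient singularity
$$\tfrac1r\bigl(1,\;k,\;(m-1)k/n\bigr).$$
The group fixes no divisor, so the minimal log discrepancy is the least coordinate sum of a positive vector $w$ in the associated lattice. On such vectors, each of $rw_1$, $w_1+mw_2$, and $w_1+w_2+nw_3$ is a positive integer, and all three equal $1$ at the displayed generator. The coordinate sum is a positive combination of these three forms. Hence the minimal log discrepancy is
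$$\frac1n+\Bigl(1-\frac1n\Bigr)b,\qquad\text{where }b=\frac1m+\frac{m-1}{mr}.$$
Letting first $k$ and then $m$ tend to infinity shows that $1/n\in\partial^2\mld(3)$. The singularity $\frac1r(1,k,0)$ has minimal log discrepancy $1+b$ at the origin, which gives $1\in\partial^2\mld(3)$ in the same way. Finally, $0\in\partial^2\mld(3)$ because this set is closed.
\end{proof}

\section{Proof of Theorem~\ref{thm:prog}}\label{sec:prog}

\subsection{Changing the order of the group}\label{sec:change}
Let $(\Lambda_i,f_i)$ converge to $(L,g)$, where $\dim L^\circ=1$ and $\chi\neq0$. Keep the notation $u,r_i$ of Section~\ref{sec:line}, and note that $r_i\to\infty$. We construct a second sequence with the same limit.

The group $\Z^4/L^\vee$ has rank one, and its torsion subgroup consists of the finitely many classes orthogonal to $u$. For large $i$, the subgroup $\Lambda_i^\vee/L^\vee$ contains no nonzero torsion class. It is therefore generated by one class $\theta_i$, which we may choose with $\ip{\theta_i}{u}=r_i$. Decompose
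$$f_i=\sum_{n\in\Z}f_{i,n},$$
where the exponents of $f_{i,n}$ lie in $\psi+n\theta_i+L^\vee$. Thus $f_{i,0}=g_i$.

Choose $Q\in\N$ so divisible that the vectors $(Q/u_j)e_j$, for $u_j\neq0$, are integral and congruent to one another modulo $L^\vee$. Call their common class $\eta$. Let
$$h=\sum_{j:\,u_j>0}\lambda_jx_j^{Q/u_j},$$
with very general coefficients $\lambda_j\in\CC$. Given any natural numbers $k_i$, define
$$\Lambda_i':=\{w\in L:\ip{\theta_i+k_i\eta}{w}\in\Z\},\qquad f_i':=\sum_{n\geq0}h^{k_in}f_{i,n},\qquad r_i':=r_i+k_iQ.$$
Then $f_i'$ is $\Lambda_i'$-homogeneous, and $\Lambda_i'\cap L^\circ=\Z u/r_i'$. Both $r_i'$ and the multiplicity of $f_i'-f_i$ tend to infinity. So the pairs $(\Lambda_i',f_i')$ are mild for large $i$ and converge to $(L,g)$.

Let $(w,s)$ be optimal for $(L,g)$, and let $\rho>0$. Say that $(w,s,\rho)$ is \emph{good} for $(\Lambda_i,f_i)$ if $w+(\rho/r_i)u$ is a positive vector of $\Lambda_i$ and
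$$c_{f_i}\bigl((w,s)+(\rho/r_i)u\bigr)=c_g(w,s).$$
Define goodness for $(\Lambda_i',f_i')$ in the same way, with $r_i'$ in place of $r_i$.

\begin{lemma}\label{lem:good}
Fix $(w,s,\rho)$. For all large $i$, this triple is good for $(\Lambda_i,f_i)$ if and only if it is good for $(\Lambda_i',f_i')$.
\end{lemma}

\begin{proof}
Recall that $J=J(w)$ is nonempty and that $u$ is positive on $J$. Hence $\ip{\eta}{w}\in\Z$, and both weights are positive for large $i$. The two lattice conditions both say that $\ip{\theta_i}{w}+\rho\in\Z$, and we assume that this holds. Put
$$F_n(y)=t^{n\rho-s}f_{i,n}(t^wy),\qquad H(y)=h(t^wy)\in R[y].$$
By \eqref{eq:positive}, the terms of $f_i$ with $n<0$ are not active. So, by \eqref{eq:power}, the two contact loci are
$$C=\Bigl\{y:\sum_{n\geq0}F_n(y)\in R\Bigr\},\qquad C'=\Bigl\{y:\sum_{n\geq0}H(y)^{k_in}F_n(y)\in R\Bigr\}.$$
Both have codimension at least $c:=c_g(w,s)$, by Lemma~\ref{lem:basic}(e) and \eqref{eq:generic}. We split them according to whether $H(y)$ is a unit.

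The element $H(y)$ fails to be a unit exactly when $h_J(y_J(0))=0$, where $h_J$ is the restriction of $h$ to $\A^J$. This equation is homogeneous for the action of $u$ and for the positive grading in the proof of Lemma~\ref{lem:basic}, taken at either of our two weights. The proof of Lemma~\ref{lem:basic}(e) therefore applies with this equation added. It shows that the non-unit parts of $C$ and $C'$ have codimension at least that of
$$C_{g_i}(w,s)\cap\{h_J(y_J(0))=0\}.$$
The pair $(w+e_J,s)$ has positive weight, so it is not optimal for $(L,g)$. By Lemma~\ref{lem:basic}(b) and \eqref{eq:generic}, no top component of $C_{g_i}(w,s)$ lies in $\{y_J(0)=0\}$ when $i$ is large. Since $h$ is very general, $h_J(y_J(0))$ does not vanish identically on any top component. So the non-unit parts of $C$ and $C'$ have codimension greater than $c$.

For the unit parts, work modulo a high power of $t$. We have $H(z^uy)=z^QH(y)$ for $z\in R^\times$. Hence the map
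$$\{H=1\}\times R^\times\to\{H\in R^\times\},\qquad(y,z)\mapsto z^uy,$$
is surjective with finite fibers. The preimages of $C$ and $C'$ are defined by
$$\sum_{n\geq0}z^{nr_i}F_n(y)\in R\qquad\text{and}\qquad\sum_{n\geq0}z^{nr_i'}F_n(y)\in R,$$
respectively. These are the preimages of the single locus $\{(y,\zeta):\sum_{n\geq0}\zeta^nF_n(y)\in R\}$ under $\zeta=z^{r_i}$ and $\zeta=z^{r_i'}$. Both power maps are surjective with finite fibers. So the unit parts of $C$ and $C'$ have the same codimension, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:shift}
Suppose that the conclusion of Lemma~\ref{lem:line} holds for $(\Lambda_i,f_i)$, with constant $\rho$. Suppose also that these pairs are normalized and that each $f_i$ has at worst an isolated singularity. Then, for infinitely many $i$,
$$a+\frac{\rho\,\chi(u)}{r_i+k_iQ}\in\mld(3,\cS).$$
\end{proposition}

\begin{proof}
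By assumption, some triple $(w,s,\rho)$ is good for every $(\Lambda_i,f_i)$. Apply Lemma~\ref{lem:line} to the second sequence. On a subsequence, it gives a triple $(w',s',\rho')$ that is good for every $(\Lambda_i',f_i')$, with
$$\mu(\Lambda_i',f_i')=a+\rho'\chi(u)/r_i'.$$
By Lemma~\ref{lem:good}, both triples are eventually good for both sequences. The minimality of $\mu(\Lambda_i,f_i)$ gives $\rho\leq\rho'$, and that of $\mu(\Lambda_i',f_i')$ gives $\rho'\leq\rho$. So the number in the statement is $\mu(\Lambda_i',f_i')$.

If $f_i$ is a coordinate, then $f_i'=f_i$ and Lemma~\ref{lem:adjunction} finishes the proof. Otherwise $f_i$ has an isolated singular point, so it lies in none of the ideals $(x_j)$ and $(x_j,x_l)^2$. Fix one of these ideals, and take a monomial $x^m$ of $f_i$ outside it, belonging to $f_{i,n}$, say. If $n=0$, then $m\in\psi+(\Lambda_i')^\vee$. If $n\neq0$, then $\ip{m-\psi}{u}=nr_i$ shows that, for large $i$, some index $p$ has $nu_p>0$ and $m_p\geq2$. The variable $x_p$ does not occur in the generators of our ideal. Hence
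$$x^m\,x_p^{nk_iQ/u_p}$$
is a monomial outside the ideal, and its exponent lies in $\psi+(\Lambda_i')^\vee$. Lemma~\ref{lem:realize} now applies to $(\Lambda_i',f_i')$.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:prog}]
By Theorem~\ref{thm:main}, there are $\varepsilon>0$ and $I\in\N$ such that
$$\mathcal N:=\{1/(b-a):b\in\mld(3,\cS),\ 0<|b-a|<\varepsilon\}\subseteq\tfrac1I\N.$$
We claim that some $\alpha\in\N$ satisfies $\nu+\alpha\in\mathcal N$ for all sufficiently large $\nu\in\mathcal N$. Granting this, each residue class of $\frac1I\Z$ modulo $\alpha$ either meets $\mathcal N$ in a finite set or has all of its large elements in $\mathcal N$. The theorem then follows after decreasing $\varepsilon$.

If the claim fails, then for every $i$ there is $\nu_i\in\mathcal N$ with $\nu_i\geq i$ and $\nu_i+i!\notin\mathcal N$. Put $a_i=a+1/\nu_i$. Since $a\notin\cU$, the containments \eqref{eq:containments} give $a_i\in\cH_0$ for large $i$. Write $a_i=\mu(\Lambda_i,f_i)$, where the pair is normalized and $f_i$ has at worst an isolated singularity. Pass to a convergent subsequence, retaining the original indices. By Lemma~\ref{lem:limit}, Proposition~\ref{prop:dimension}, and Lemma~\ref{lem:line}, we may assume that we are in the setting of Section~\ref{sec:change} and that $\nu_i=r_i/(\rho\chi(u))$.

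The number $k_i:=i!\,\rho\chi(u)/Q$ is a natural number for large $i$. With this choice, Proposition~\ref{prop:shift} shows that $\nu_i+i!\in\mathcal N$ for infinitely many $i$. This contradiction proves the claim.
\end{proof}

\end{document}
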